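\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\V}{\mathsf V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\px}{\partial_x}
\allowdisplaybreaks

\title[Inelastic collisions for the Euler-Poisson system]{Inelastic collisions of solitary waves for the isothermal Euler-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that overtaking collisions of ion-acoustic solitary waves are inelastic. Let $c_1$ be any speed on the linearly stable part of the branch, which contains all small waves. For all slower speeds $c_2$ outside a discrete set, no solution of the isothermal Euler-Poisson system, smooth or with shocks, is a sum of these two waves both as $t\to-\infty$ and as $t\to+\infty$. In the Korteweg-de Vries (KdV) regime, the result covers every fixed amplitude ratio other than $2/3$. The obstruction is a sound wave that is emitted backwards long before the two waves meet. We also construct the incoming two-wave solutions, and we show that every such solution converges exponentially fast as $t\to-\infty$.
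\end{abstract}

\maketitle

\section{Introduction}

In one space dimension and in non-dimensional variables, the ions of an electrostatic plasma with Boltzmann electrons obey the isothermal Euler-Poisson system
\begin{equation}\label{EP}
\left\{\begin{aligned}
&\partial_t\rho+\px(\rho u)=0,\\
&\partial_tu+u\px u+K\px\log\rho=-\px\phi,\\
&-\px^2\phi=\rho-e^\phi .
\end{aligned}\right.
\end{equation}
The unknowns are the density $\rho=1+n$, the velocity $u$ and the potential $\phi$. The constant $K>0$ is the ratio of the ion and electron temperatures. Let $\V=\sqrt{1+K}$ be the ion sound speed. For each $c$ in an interval $(\V,c_K)$ there is a smooth solitary wave $(n_c,u_c,\phi_c)(x-ct)$, see \cite{CDMS}. When $\ve=c-\V$ is small, it is a KdV soliton to leading order \cite{BK1}.

KdV solitons have two characteristic properties: they are stable, and they pass through each other without any loss. Bae and Kwon \cite{BK2} established the first property for the small solitary waves of \eqref{EP} at the linear level. Since then, Bae, Cuccagna and Maeda \cite{BCM} have proved conditional asymptotic stability, and Rousset and Sun \cite{RS} have proved stability under localized three-dimensional perturbations.

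This paper is about the second property. Collisions of ion-acoustic solitary waves were already observed in the experiments of \cite{ITB}. Computations for cold ions led Li and Sattinger \cite{LS} to call overtaking collisions ``virtually elastic''; see also \cite{HNS}. Formal normal form theory suggests a small defect \cite{HiK}. We know of no proof in either direction.

Proofs of inelasticity go back to Martel and Merle. For the quartic generalized KdV equation they treated solitons of very different sizes \cite{MM1}, nearly equal solitons \cite{MM2}, and explicit ranges of speeds \cite{MM3}; see \cite{MMM} for the BBM equation. Those equations are semilinear and unidirectional. The system \eqref{EP} is quasilinear, its solutions may become singular \cite{BCK}, and its energy-momentum functional is indefinite. On the other hand, it carries sound in both directions, and this is the source of our obstruction.

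\subsection{Main Results}
With $m=\rho u$ and $U=(n,m)$, we write \eqref{EP} as
\begin{equation}\label{cons}
\partial_tU+\px\cF(U)=0,\qquad \cF(U)=\Big(m,\ \frac{m^2}{\rho}+Kn+e^\phi-1-\frac12\phi_x^2\Big),
\end{equation}
where $\phi$ is determined by $n$. The energy density and its flux are
\begin{gather*}
e=\tfrac12\rho u^2+K(\rho\log\rho-n)+\tfrac12\phi_x^2+(\phi-1)e^\phi+1,\\
q=m\big(\tfrac12u^2+K\log\rho\big)+\phi\,(m-\phi_{xt}).
\end{gather*}
An \emph{entropy solution} on a time interval $I$ is a weak solution $U\in C(I;L^2)$ of \eqref{cons} such that $U$ and $1/\rho$ are bounded on $I\times\R$ and $\partial_te+\px q\le0$. It is \emph{conservative} if equality holds, as it does for $H^2$ solutions.

The solitary wave is $R_c=(n_c,cn_c)$. We say that $U$ is \emph{asymptotic to the waves $c_1,\dots,c_N$} as $t\to\pm\infty$ if
\[
\Big\|U(t)-\sum_jR_{c_j}(\cdot-x_j(t))\Big\|_{L^2\cap L^\infty}\to0
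\quad\text{for some }x_j(t)\text{ with }\frac{x_j(t)}t\to c_j .
\]
No rate of convergence is required. We set
\[
\sigma(\kappa)=\sqrt{K+(1-\kappa^2)^{-1}},\qquad \mathsf s(b)=\sqrt{K+(1-b^2)^{-2}}.
\]
The decay rate $\gamma=\gamma(c)\in(0,1)$ of $R_c$ is given by $\sigma(\gamma)=c$.

Let $\cL_c=\px(c-D\cF(R_c))$ be the linearized operator, and let $L^2_\beta$ and $H^s_\beta$ be the spaces with weight $e^{\beta x}$. We call the speed $c$ \emph{stable} if, for some $\beta\in(0,\gamma(c)/6]$, the following holds in $L^2_\beta$: the operator $\cL_c$ generates a $C_0$-semigroup, $0$ is an isolated eigenvalue of algebraic multiplicity two, and the semigroup decays exponentially on the kernel of the corresponding spectral projection $\cP$.

Bae and Kwon \cite[Proposition 1.2 and Theorem 1.3]{BK2} prove these properties for $\beta=c_0\sqrt\ve$, for any fixed $c_0\in(0,\sqrt{2\V/3})$ and all small $\ve$. They use the variables $(n,u)$, which gives a conjugate operator. Since $\gamma\sim\sqrt{2\V\ve}$, the choice $c_0=\sqrt{2\V}/7$ shows that
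\[
c_*:=\sup\{c\le c_K:\text{ every speed in }(\V,c)\text{ is stable}\}>\V .
\]
Throughout the paper,
\[
\V<c_2<c_1<c_*,\qquad\gamma_j=\gamma(c_j),\qquad\lambda=\gamma_2(c_1-c_2).
\]
We first describe the solutions before the collision.

\begin{proposition}[Incoming solutions]\label{incoming}
\textup{(a)} If an entropy solution is asymptotic to the waves $c_1,c_2$ as $t\to-\infty$, then there are $a_1,a_2\in\R$ such that, for $t\to-\infty$,
\begin{equation}\label{rate}
\Big\|U(t)-\sum_{j=1,2}R_{c_j}(\cdot-c_jt-a_j)\Big\|_{L^2}\le Ce^{\lambda t}.
\end{equation}
\textup{(b)} For all $a_1,a_2$ there is a classical solution on an interval $(-\infty,T]$ which satisfies \eqref{rate} in the $H^3$ norm.
\end{proposition}

Put $s_*=\mathsf s(\lambda/c_1)$. We shall see that $\V<s_*<c_2$.

\begin{theorem}[Inelasticity]\label{main}
For every $c_1\in(\V,c_*)$ there is a set $\Sigma(c_1)\subset(\V,c_1)$, with no accumulation point in $[\V,c_1)$, such that the following holds for all $c_2\in(\V,c_1)\setminus\Sigma(c_1)$.
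\begin{enumerate}
\item No entropy solution on $\R$ is asymptotic to the waves $c_1,c_2$ both as $t\to-\infty$ and as $t\to+\infty$.
\item Every conservative solution on $\R$ which is asymptotic to the waves $c_1,c_2$ as $t\to-\infty$ leaves a wake:
\[
\limsup_{t\to+\infty}\|U(t)\|_{(L^2\cap L^\infty)(-\infty,st)}>0\qquad\text{for every }s>s_*.
\]
In particular, as $t\to+\infty$ it is not asymptotic to any finite family of waves with speeds larger than $s_*$.
\end{enumerate}
\end{theorem}

For small waves we can locate the exceptional set.

\begin{theorem}[The KdV regime]\label{small}
Let $\mathcal I$ be a compact subset of $(0,1)\setminus\{2/3\}$. There is $\ve_0>0$ such that $c_1<c_*$ and $c_2\notin\Sigma(c_1)$ whenever
\[
0<c_1-\V\le\ve_0,\qquad\frac{c_2-\V}{c_1-\V}\in\mathcal I.
\]
\end{theorem}

Thus the elastic two-soliton solutions of the KdV equation with these amplitude ratios have no exact counterpart in the plasma. Theorem \ref{small} involves no stability hypothesis. We do not prove that $\Sigma(c_1)$ is empty; see Section \ref{remarks}.

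The mechanism is as follows. Long before the collision, the faster wave meets the tail $e^{\gamma_2(x-c_2t)}$ of the slower one. It scatters a part of this tail into a left-moving front $e^{\mu(x+\sigma(\mu)t)}$, where $\mu(c_1+\sigma(\mu))=\lambda$. This front decays more slowly as $x\to-\infty$ than an outgoing sum of solitary waves allows. Its amplitude is proportional to an \emph{emission coefficient} $\fa$, defined by a linear ODE, and $\Sigma(c_1)$ is the zero set of $\fa$. The idea of comparing the tails of incoming and outgoing multi-solitons is due to Martel and Merle \cite{MM3}. Here we apply it to the second branch of the dispersion relation.

The coefficient $\fa$ is very small for small waves, because the terms of its natural order cancel. We compute it with the help of the Galilean and scaling symmetries of the isothermal system. For a faster wave of any amplitude, they give
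\begin{equation}\label{a0}
\lim_{c_2\to\V}\fa=\frac S4+\frac{Q^2-2SM}{4Q'}\qquad\text{at }c=c_1,
\end{equation}
where
\[
M(c)=\int n_c\,dx,\qquad Q(c)=\int n_cu_c\,dx,\qquad S(c)=\int(\px\phi_c)^2dx .
\]
We show that \eqref{a0} is positive along the stable branch. In the KdV scaling, the same symmetries provide an approximate left-moving solution which is accurate enough to find the first nonzero term of $\fa$.

The proof of Proposition \ref{incoming} uses exponential weights as in \cite{PW} and the relative entropy method \cite{Da,Di}, in the form adapted to Boltzmann electrons (compare \cite{HK}). The combination of a monotonicity formula with a linear decay estimate appears in \cite{Mi} and, for \eqref{EP}, in \cite{BCM}, where a cutoff is also used in the orthogonality conditions. The compactness construction of multi-solitons follows \cite{Ma}; see \cite{MRT} for a quasilinear problem.

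Section \ref{prelim} collects facts about the solitary waves and the energy flux. Proposition \ref{incoming} is proved in Section \ref{secin}. In Section \ref{secback} we define $\fa$ and show that it vanishes if there is no wake. Section \ref{secnon} contains the two computations of $\fa$ and the proofs of the theorems. Open questions are listed in Section \ref{remarks}.

\section{Solitary waves and the energy flux}\label{prelim}

\subsection{The profiles}
We recall some facts from \cite[Section 2]{BK2}. The functions $n_c,u_c,\phi_c$ are even and positive, and $c-u_c>\sqrt K$. Dropping the index $c$, we have $\rho(c-u)=c$ and
\begin{equation}\label{profile}
\phi=\frac{c^2}2(1-\rho^{-2})-K\log\rho,\qquad
\frac12\phi_x^2=\frac{c^2}\rho+K\rho+e^\phi-c^2-K-1 .
\end{equation}
The profile is homoclinic to a saddle with exponents $\pm\gamma$. Hence it is smooth in $c$, and $R_c\sim\alpha_ce^{-\gamma|x|}(1,c)$ with $\alpha_c>0$. Its $x$-derivatives are $O(e^{-\gamma|x|})$, and $\partial_cR_c=O((1+|x|)e^{-\gamma|x|})$.

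The limiting speed $c=c_K$ satisfies
\[
\log\big(1+(c-\sqrt K)^2\big)=\tfrac12(c^2-K)-K\log(c/\sqrt K)\ge\tfrac12(c-\sqrt K)^2 .
\]
Therefore $c_K<\sqrt K+\sqrt3\le2\V$, and so $\lambda/c_1<\gamma_2/2$. Since $\mathsf s(b)\le\sigma(\sqrt2b)$, we obtain $s_*<c_2$.

By the Poisson equation, $\cF(U)=(m,\ \sigma(\px)^2n+\cN(U))$, where
\begin{equation}\label{N}
\cN(U)=\frac{m^2}\rho-\frac12\phi_x^2+\big(1-(1-\px^2)^{-1}\big)(e^\phi-1-\phi).
\end{equation}
The system is invariant under translations, Galilean boosts, and the scaling
\[
(\rho,m,\phi)\mapsto(\alpha\rho,\alpha m,\phi+\log\alpha)(\sqrt\alpha\,t,\sqrt\alpha\,x).
\]
Writing $R=R_c$, $\cL=\cL_c$, $Y_g=(0,\rho)$ and $Y_s=(1,0)+R+\frac x2\px R$, we obtain
\begin{equation}\label{symm}
\cL\px R=0,\qquad\cL\partial_cR=\cL Y_g=-\px R,\qquad\cL Y_s=0 .
\end{equation}
The perturbation of the potential associated with $Y_s$ is $1+\frac x2\phi_x$.

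The adjoint kernel found in \cite[Section 2]{BK2} gives the functional
\[
Z(y)=\int\Big(uy_1+\frac n\rho(y_2-uy_1)\Big)dx,\qquad Z(\cL y)=0 .
\]
Direct integration yields
\begin{equation}\label{Z}
Z(\px R)=0,\quad Z(\partial_cR)=Q',\quad Z(Y_g)=M,\quad Z(Y_s)=cM-Q/2 .
\end{equation}

\begin{lemma}\label{MQS}
We have $S'=Q$ and
\[
\mathcal M:=\int\cN(R_c)\,dx=(c^2-\V^2)M=cQ-S/2 .
\]
For $c\in(\V,c_*)$, we have $Q'>0$ and $Q^2>2SM$.
\end{lemma}

\begin{proof}
The two expressions for $\mathcal M$ follow by integrating $\sigma(\px)^2n+\cN(R)=c^2n$ and \eqref{N}. Regard the right side of the second identity in \eqref{profile} as a function $g(\phi,c)$. Then $\partial_cg=cn^2/\rho=nu$ and $S=2\int_0^{\phi(0)}\sqrt{2g}\,d\phi$. This gives $S'=Q$.

Let $c$ be stable. If $Q'=0$, then $Z$ vanishes on $\operatorname{Ran}\cP$ by \eqref{Z}. It also vanishes on $\ker\cP\subset\operatorname{Ran}\cL$, which is impossible. Now $Q>0$, and $M,Q,S\to0$ as $c\to\V$ by \cite[Theorem 2.1]{BK2}. Hence $Q'>0$ on $(\V,c_*)$, and $S\le(c-\V)Q$ there. Finally,
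\[
\Delta:=(c^2-\V^2)(Q^2-2SM)=(c^2-\V^2)Q^2-2cSQ+S^2
\]
vanishes at $c=\V$ and satisfies $\Delta'=2Q'\big((c^2-\V^2)Q-cS\big)>0$.
\end{proof}

\subsection{The energy flux}
If $n\in L^2$ and $\rho,1/\rho$ are bounded, the Poisson equation has a unique solution $\phi\in H^2$, and $\inf\rho\le e^\phi\le\sup\rho$. The difference $\varphi$ of the potentials of two densities $\rho,\bar\rho\ge\kappa^2$ solves a linear equation $-\varphi_{xx}+b\varphi=\rho-\bar\rho$ with $b\ge\kappa^2$. Hence
\begin{equation}\label{green}
|\varphi|+|\varphi_x|\le Ce^{-\kappa|\cdot|}*|\rho-\bar\rho| .
\end{equation}
For an entropy solution, $n\in C^1(I;H^{-1})$, and therefore $\phi\in C^1(I;H^1)$. Differentiating the Poisson equation in time shows that $J=m-\phi_{xt}$ solves
\begin{equation}\label{J}
J-\px\big(e^{-\phi}(J_x+g)\big)=\tilde m
\end{equation}
with $g=0$ and $\tilde m=m$.

\begin{lemma}\label{flux}
Given $0<b_0<b<1$, there is $\delta>0$ with the following property. Let $J\in H^1$ solve \eqref{J} with $\phi$ bounded. Let $\varpi>0$ be a bounded Lipschitz weight with $\varpi'/\varpi$ bounded. Suppose that $\phi\ge-\delta$ and $|\varpi'|\le2b_0\varpi$ outside a set $\mathcal B$. Then, for all $\tilde n,\varphi\in L^2$,
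\[
\int\varpi\big(K|\tilde n\tilde m|+|\varphi J|\big)\le\frac{\mathsf s(b)}2\int\varpi(\tilde m^2+K\tilde n^2+\varphi^2)+C\int\varpi g^2+C\int_{\mathcal B}\varpi J^2 .
\]
The constant $C$ depends on $\varpi$ only through $\sup|\varpi'/\varpi|$.
\end{lemma}

\begin{proof}
Test \eqref{J} with $\varpi J$. With $k=\varpi'/\varpi$, we have
\[
e^{-\phi}(J_x+g)(J_x+kJ)\ge-\tfrac14e^{-\phi}(kJ-g)^2\ge-b^2J^2-Cg^2-C1_{\mathcal B}J^2 .
\]
It follows that $\int\varpi J^2\le(1-b^2)^{-2}\int\varpi\tilde m^2+C\int\varpi(g^2+1_{\mathcal B}J^2)$. Now use
\[
K|\tilde n\tilde m|+|\varphi J|\le\frac{\mathsf s(b)}2(K\tilde n^2+\varphi^2)+\frac{K\tilde m^2+J^2}{2\mathsf s(b)}.\qedhere
\]
\end{proof}

\section{Incoming solutions}\label{secin}

\subsection{An estimate near two separated waves}

\begin{lemma}\label{apriori}
There are $\delta,C>0$ with the following property. Let $U$ be an entropy solution on $[t_0,t_1]$. Suppose that for each $t$ there are $\hat x_1,\hat x_2$ such that
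\[
\hat x_2-\hat x_1\ge1/\delta,\qquad d(t):=\Big\|U(t)-\sum_jR_{c_j}(\cdot-\hat x_j)\Big\|_{L^2\cap L^\infty}\le\delta .
\]
Then there are $C^1$ functions $v_j,x_j$ with $|v_j-c_j|+|x_j-\hat x_j|\le Cd$ for which
\[
W=U-\sum_jR_{v_j}(\cdot-x_j),\qquad\iota=e^{-\gamma(v_2)(x_2-x_1)}
\]
satisfy
\begin{gather}
|\dot v_j|+|\dot x_j-v_j|\le C(\|W\|_{L^2}+\iota),\label{mod}\\
\|W(t)\|_{L^2}\le C\big(\|W(t_0)\|_{L^2}+\|\iota\|_{L^1(t_0,t)}+\|\iota\|_{L^2(t_0,t)}\big).\label{West}
\end{gather}
The functions $v_j(t),x_j(t)$ depend only on $U(t)$.
\end{lemma}

\begin{proof}
We choose a large number $A_0$, then a large length $\ell$, and finally $\delta$. In this proof, $C$ and $c_0>0$ do not depend on $\ell$ or $\delta$, while $C_\ell$ may depend on $\ell$. The symbol $o(1)$ tends to zero as $\delta\to0$ for fixed $\ell$.

\emph{Step 1: Weights and modulation.} Let $\beta=\beta_j$, $\cL_j$ and $\cP_j$ correspond to the stable speed $c_j$. Define
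\[
\omega_j=e^{-5\beta|x|},\qquad
w_j=\begin{cases}e^{2\beta x},&x\le0,\\ e^{3\beta x},&0\le x\le\ell,\\ e^{5\beta\ell-2\beta x},&x\ge\ell,\end{cases}
\]
\[
\Theta_j=\exp\Big(A_0\int_{-\infty}^x\omega_j\Big),\qquad\chi_j=\Theta_j\Big(1+\int_{-\infty}^xw_j\Big).
\]
Then
\[
|w_j'|\le3\beta w_j,\quad w_j\ge e^{-2\beta|x|},\quad\Theta_jw_j\le3\beta\chi_j,\quad\omega_j\chi_j\le Ce^{-2\beta|x|}.
\]
From now on these functions are centered at $x_j(t)$. All cross terms between the two waves are handled by the following remark. If $|h|\le C_\ell$ and $h=o(1)$ on bounded neighborhoods of $x_j$, then
\begin{equation}\label{cross}
|h|\,\omega_j\le o(1)\min(w_j,\sqrt{w_j}).
\end{equation}

The principal matrix of $\cL_j$ has the eigenvalues $c_j-u_{c_j}\pm\sqrt K>0$, and the rest of $\cL_j$ is bounded on $L^2_\beta$. Hence $1-\cL_j$ is an isomorphism from $L^2_\beta$ onto $H^{-1}_\beta$. Conjugating by it, we see that the semigroup also decays exponentially on $\ker\cP_j$ in $H^{-1}_\beta$. The projection $\cP_j$ is given by pairing with two functions in $H^2_{-\beta}$.

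Let $\zeta(x)=\zeta_0(x-\ell)$, where $\zeta_0$ is smooth, equals $1$ for $x\le0$, and vanishes for $x\ge1$. We determine $v_j,x_j$ by
\[
\cP_jW_j=0,\qquad W_j:=\zeta\,W(t,\cdot+x_j).
\]
In the bases $\partial_cR_{c_j},\px R_{c_j}$, the Jacobian of these equations is a diagonal matrix of signs, up to $O(e^{-\beta\ell})+o(1)$. The implicit function theorem gives locally unique parameters. They are $C^1$ in time, because $U\in C^1(I;H^{-1})$.

Let $\bar U=U-W$, with density $\bar\rho$, velocity $\bar u$ and potential $\bar\phi$. Set
\[
\fm_j=|\dot v_j|+|\dot x_j-v_j|,\qquad\fm=\fm_1+\fm_2 .
\]
The error $r=\partial_t\bar U+\px\cF(\bar U)$ is
\begin{equation}\label{r}
r=\sum_j\big(\dot v_j\partial_cR_{v_j}-(\dot x_j-v_j)\px R_{v_j}\big)(\cdot-x_j)+r_0,\qquad\|r_0\|_{H^3}\le C\iota .
\end{equation}
Indeed, $\gamma(v_1)>\gamma(v_2)$, so a product of the two profiles is $O(\iota)$ in every $H^s$. The function $\bar\phi$ differs from the sum of the two potentials by the solution of an elliptic equation whose source is such a product.

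Write $W=(\tilde n,\tilde m)$, $\tilde u=u-\bar u$, $\varphi=\phi-\bar\phi$, and
\[
\tilde e=\tfrac12\rho\tilde u^2+K\Big(\rho\log\frac\rho{\bar\rho}-\tilde n\Big)+\tfrac12\varphi_x^2+e^{\bar\phi}\big((\varphi-1)e^\varphi+1\big).
\]
This density is comparable to $|W|^2+\varphi^2+\varphi_x^2$, and its integral is comparable to $\|W\|_{L^2}^2$. Let $\cD_j=\int w_j\tilde e$ and $\cD=\cD_1+\cD_2$.

\emph{Step 2: A local estimate in a negative norm.} In the frame of the $j$-th wave,
\[
\partial_tW_j=\cL_jW_j+f_j,\qquad f_j=[\zeta,\cL_j]W+\zeta\px G_j-\zeta r,
\]
where
\[
G_j=(\dot x_j-c_j)W-\big(\cF(U)-\cF(\bar U)-D\cF(R_{c_j})W\big).
\]
We have $[\zeta,\cL_j]=-\zeta'(c_j-D\cF)-\px[\zeta,D\cF]$. By \eqref{green}, the kernel of the last commutator is $O(e^{-|x-\ell|-|y-\ell|})$. Since $e^{-|x-\ell|}\le e^{-3\beta\ell}w_j$, we find
\[
\|[\zeta,\cL_j]W\|_{H^{-1}_\beta}\le Ce^{\beta\ell}\|e^{-|x-\ell|/2}W\|_{L^2}\le Ce^{-\beta\ell/2}\cD_j^{1/2}.
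\]
Let $j'$ be the other index. The resolvent identity for the Poisson equation gives
\[
|G_j|\le|\dot x_j-c_j||W|+h+e^{-|\cdot|}*h,\qquad h=(C\omega_{j'}+o(1))\,\tilde e^{1/2}.
\]
By \eqref{cross}, it follows that
\[
\|\zeta\px G_j\|_{H^{-1}_\beta}\le C_\ell\|e^{-\beta|x|}G_j\|_{L^2}\le o(1)(\cD^{1/2}+\fm).
\]
The identity $\cP_jf_j=0$ and \eqref{r} now bound first $\fm_j$ and then $f_j$:
\begin{equation}\label{fj}
\fm_j+\|f_j\|_{H^{-1}_\beta}\le Ce^{-\beta\ell/2}\cD_j^{1/2}+o(1)\cD^{1/2}+C_\ell\iota .
\end{equation}
This proves \eqref{mod}, and it shows that $\dot x_j=c_j+o(1)$. Duhamel's formula and Young's inequality give
\begin{equation}\label{duh}
\int_{t_0}^t\|W_j\|_{H^{-1}_\beta}^2\le C_\ell\|W(t_0)\|_{L^2}^2+\int_{t_0}^t\big(Ce^{-\beta\ell}\cD_j+o(1)\cD+C_\ell\iota^2\big).
\end{equation}

\emph{Step 3: The relative energy.} Let $J=\tilde m-\varphi_{xt}$ and
\[
\tilde q=\tfrac12\rho u\tilde u^2+K\Big(\rho u\log\frac\rho{\bar\rho}-\bar u\tilde n\Big)+\varphi J .
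\]
The fluid part of $\tilde e$ obeys the usual relative entropy inequality \cite{Da}, with right side $-\bar u_x\rho\tilde u^2-\rho\tilde u\varphi_x+O(|r||W|)$. For the electric part, we differentiate the equation of $\varphi$ in time:
\begin{equation}\label{phit}
-\varphi_{xxt}+e^\phi\varphi_t=-\tilde m_x-g,\qquad g:=(e^\phi-e^{\bar\phi})\bar\phi_t+r^{(1)},
\end{equation}
where $r^{(1)}$ is the first component of $r$. Multiply \eqref{phit} by $\varphi$, add the fluid inequality, and use $\tilde m=\rho\tilde u+\bar u\tilde n$. The result is
\begin{equation}\label{rel}
\begin{split}
\partial_t\tilde e+\px\tilde q&\le-\bar u_x\rho\tilde u^2+\bar u\tilde n\varphi_x+\bar\phi_te^{\bar\phi}(1+\varphi-e^\varphi)+C_0|r|\tilde e^{1/2}\\
&\le C_0(\omega_1+\omega_2)\tilde e+C_0|r|\tilde e^{1/2}.
\end{split}
\end{equation}
Here and below, $C_0$ does not depend on $A_0$. By \eqref{phit}, $J$ solves \eqref{J}.

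Let $\Lambda_1=1$, $\Lambda_2=\sup\chi_1$ and $\chi=\chi_1+\Lambda_2(\chi_2-1)$. By \eqref{cross}, we have $\chi\omega_j\le\Lambda_j\chi_j\omega_j+o(1)w_j$. We test \eqref{rel} with $\chi$. This produces the terms
\[
\Lambda_j\int\chi_j'(\tilde q-\dot x_j\tilde e),\qquad\chi_j'=A_0\omega_j\chi_j+\Theta_jw_j .
\]
The fluid part of $\tilde q$ is at most $\bar u+\sqrt K+o(1)$ times the fluid part of $\tilde e$. Since $c_j-u_{c_j}>\sqrt K$ uniformly in $x$,
\begin{equation}\label{hyp}
\tilde q-\dot x_j\tilde e\le-c_0\tilde e+C_0J^2+C_0\omega_{j'}\tilde e,
\end{equation}
with $c_0$ independent of $A_0$. We use \eqref{hyp} for the part $A_0\omega_j\chi_j$ of the weight.

For the part $\varpi=\Theta_jw_j$, note that
\[
\tilde q-K\tilde n\tilde m-\varphi J\qquad\text{and}\qquad\tilde e-\tfrac12(\tilde m^2+K\tilde n^2+\varphi^2+\varphi_x^2)
\]
are bounded by $(C_0\omega_1+C_0\omega_2+o(1))\tilde e$. We apply Lemma \ref{flux} with $b_0=7\beta/4$, $b=2\beta$ and the bounded interval $\mathcal B=\{A_0\omega_j>\beta/2\}$. Since $\mathsf s(2\beta)<c_j$, we obtain
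\[
\begin{split}
\int\varpi(\tilde q-\dot x_j\tilde e)\le{}&-c_0\cD_j+C_0\int\omega_j\chi_j\tilde e+C(\mathcal K_j+\fm_j^2)\\
&+o(1)(\cD+\fm^2)+C_\ell\iota^2,
\end{split}
\]
where $\mathcal K_j=\int e^{-2\beta|x-x_j|}(\varphi^2+J^2)$. We fix $A_0$ so large that \eqref{hyp} absorbs all multiples of $\int\omega_j\chi_j\tilde e$, including those coming from \eqref{rel}.

To bound $\mathcal K_j$, test the equation of $\varphi$ with $e^{-2\beta|x-x_j|}\varphi$, and test \eqref{J} with $e^{-2\beta|x-x_j|}J$. On the right sides, split $W=\zeta W+(1-\zeta)W$. This gives
\[
\mathcal K_j\le C\big(\|W_j\|_{H^{-1}_\beta}^2+e^{-5\beta\ell}\cD_j+\fm_j^2\big)+o(1)(\cD+\fm^2)+C\iota^2 .
\]
By \eqref{r}, we also have
\[
\int\chi|r|\tilde e^{1/2}\le C\sum_j\Lambda_j\fm_j\cD_j^{1/2}+o(1)\fm\cD^{1/2}+C_\ell\iota\|W\|_{L^2}.
\]
Inserting \eqref{fj}, we arrive at
\[
\begin{split}
\frac d{dt}\int\chi\tilde e+c_0\sum_j\Lambda_j\cD_j\le{}&C\sum_j\Lambda_j\big(\|W_j\|_{H^{-1}_{\beta_j}}^2+e^{-\beta_j\ell/2}\cD_j\big)\\
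&+o(1)\cD+C_\ell(\iota\|W\|_{L^2}+\iota^2).
\end{split}
\]

\emph{Step 4: Conclusion.} Integrate in time and use \eqref{duh}. For $\ell$ large and then $\delta$ small, all terms containing $\cD_j$ are absorbed on the left. Hence
\[
\|W(t)\|_{L^2}^2\le C_\ell\|W(t_0)\|_{L^2}^2+C_\ell\int_{t_0}^t(\iota\|W\|_{L^2}+\iota^2),
\]
which implies \eqref{West}.
\end{proof}

\subsection{Proof of Proposition \ref{incoming}}
(a) Lemma \ref{apriori} applies for all sufficiently negative times. As $t\to-\infty$, we have $W\to0$, $v_j\to c_j$ and $x_j/t\to c_j$. Thus $\iota=e^{(\lambda+o(1))t}$. Letting $t_0\to-\infty$ in \eqref{West} gives $\|W\|_{L^2}\le Ce^{\lambda t/2}$. By \eqref{mod}, $v_j-c_j$ and $x_j-c_jt-a_j$ are $O(e^{\lambda t/2})$ for some $a_j$. Therefore $\iota\le Ce^{\lambda t}$. A second use of \eqref{West} and \eqref{mod} proves \eqref{rate}.

(b) Let $R(t)$ be the sum in \eqref{rate}, and let $t_k\to-\infty$. Solve \eqref{EP} in $H^3$ with $U(t_k)=R(t_k)$; see \cite{LLS} for the local theory. Put $W=U-R$, and suppose that $\|W\|_{H^3}\le e^{3\lambda t/4}$ on $[t_k,t']$, where $t'\le T$. If $T$ is sufficiently negative, Lemma \ref{apriori} applies with $\iota\le Ce^{\lambda t}$. As in (a), it gives $\|W\|_{L^2}\le Ce^{\lambda t}$.

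Let $f(U)=(m,m^2/\rho+Kn)$. Then $W_3=\px^3W$ satisfies
\begin{gather*}
\partial_tW_3+Df(U)\px W_3=O(\omega_1+\omega_2)W_3+h,\\
\|h\|_{L^2}\le C(\|W\|_{H^2}+\|W\|_{H^3}^2+e^{\lambda t}).
\end{gather*}
Let $E$ be the squared $L^2$ norm of $W_3$, formed with the symmetrizer of $Df(U)$ and the weight $\Theta_1\Theta_2$, now centered at $c_jt+a_j$. Both characteristic speeds are below $c_j$ near the $j$-th wave. So, for large $A_0$, the derivative of the weight absorbs the terms $O(\omega_1+\omega_2)|W_3|^2$. We interpolate $\|W\|_{H^2}$ between $E^{1/2}$ and $\|W\|_{L^2}$, and obtain $\dot E\le\lambda E+Ce^{2\lambda t}$ when $T$ is sufficiently negative.

Hence $\|W\|_{H^3}\le Ce^{\lambda t}$, with $C$ independent of $k$. This improves the assumption, so the solutions exist up to time $T$ and obey this bound. A subsequence converges locally to the required solution. \qed

\section{The left-moving wave}\label{secback}

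\subsection{The emission coefficient}
We now write $c,\gamma,R,\cL$ for $c_1,\gamma_1,R_{c_1},\cL_{c_1}$. We parametrize the slower wave by $\nu=\gamma_2\in(0,\gamma)$, so that $c_2=\sigma(\nu)$. Define $\mu$ and $E_\nu$ by
\[
\lambda=\nu(c-\sigma(\nu))=\mu(c+\sigma(\mu)),\qquad E_\nu=e^{\nu x}(1,\sigma(\nu)).
\]

The equation $(\lambda-\cL)y=0$ is equivalent to a system of four first order ODEs \cite[Section 3.2]{BK2}. Its exponents at infinity solve $\kappa(c\pm\sigma(\kappa))=\lambda$. The function $\kappa(c-\sigma(\kappa))$ is odd, strictly concave on $(0,1)$, and zero at $0$ and $\gamma$. So the four exponents are $\mu\in(0,\lambda/c)$, two numbers in $(\lambda/c,\gamma)$, one of which is $\nu$, and one number in $(-1,-\gamma)$.

No exponent is imaginary, so $\lambda-\cL$ is Fredholm of index zero on $L^2$ \cite[Section 3.4]{BK2}. An $L^2$ eigenfunction would decay faster than $e^{-\gamma x}$ as $x\to+\infty$. It would then lie in $L^2_\beta$, contrary to stability. Hence $\lambda-\cL$ is invertible on $L^2$. Since $(\lambda-\cL)E_\nu=\px(0,D\cN(R)E_\nu)$ decays exponentially, there is a unique $y_\nu$ with
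\[
(\lambda-\cL)y_\nu=0,\qquad y_\nu-E_\nu\in L^2 .
\]
The coefficients of the ODE converge like $e^{-\gamma|x|}$. Therefore, for some $A_\nu\in\R$ and $\mu'>\mu$,
\begin{equation}\label{asym}
y_\nu=\begin{cases}E_\nu+O(e^{-(\gamma-\nu)x}),&x\to+\infty,\\ A_\nu e^{\mu x}(1,-\sigma(\mu))+O(e^{\mu'x}),&x\to-\infty.\end{cases}
\end{equation}
The same expansions hold for the derivatives and the potential. We define
\[
\fa(\nu)=\int e^{-\mu x}D\cN(R)y_\nu\,dx,\qquad\Sigma(c_1)=\{\sigma(\nu):\ 0<\nu<\gamma,\ \fa(\nu)=0\}.
\]
The resolvent is analytic, so $\fa$ is real analytic on $(0,\gamma)$.

For a pair $y=(y_1,y_2)$, let $B[y]=y_2-\sigma(\px)y_1$ be its left-moving component. Then $B[E_\nu]=0$. Taking the two-sided Laplace transform of the equation, we find for $0<\kappa<\mu$
\begin{equation}\label{laplace}
\int e^{-\kappa x}B[y_\nu-E_\nu]\,dx=\frac{-\kappa}{\lambda-\kappa(c+\sigma(\kappa))}\int e^{-\kappa x}D\cN(R)y_\nu\,dx .
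\end{equation}
By \eqref{asym}, the singular part of the left side at $\kappa=\mu$ is $-2\sigma(\mu)A_\nu/(\mu-\kappa)$. Thus $A_\nu$ is a nonzero multiple of $\fa(\nu)$.

\subsection{Solutions without a wake}

\begin{proposition}\label{criterion}
Let $U$ be a conservative solution on $\R$ which is asymptotic to the waves $c_1,c_2$ as $t\to-\infty$. Suppose that, for some $s>s_*$,
\[
\|U(t)\|_{(L^2\cap L^\infty)(-\infty,st)}\to0\qquad\text{as }t\to+\infty .
\]
Then $\fa(\gamma_2)=0$.
\end{proposition}

\begin{proof}
After a translation and a decrease of $s$, we may assume that $a_1=0$ in \eqref{rate} and that $s_*<s<c_2$. Choose
\[
\lambda/c_1<b<b_0<b_1<\gamma_2,\qquad\mathsf s(b_1)<s'<s,
\]
and put $x_*(t)=\min(c_1t,st)$.

\emph{Step 1: Decay on the left.} We claim that
\begin{equation}\label{left}
\int_{-\infty}^{x_*(t)-L}e\,dx\le Ce^{-2b_0L}\qquad(t\in\R,\ L\ge0).
\end{equation}
Given $\delta>0$, there are $T_1,L_0$ such that, in the region $x\le x_*(t)-L_0$, we have $|\phi|\le\delta$ for all $t$, and $|U|\le\delta$ for $|t|\ge T_1$. For large $|t|$ this follows from the hypotheses, \eqref{rate} and \eqref{green}. For $|t|\le T_1$ it follows from \eqref{green} and the continuity of $U$ in $L^2$.

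Let $\psi=(1+e^{2b_0x})^{-1}$ and $\varpi=-\psi'$, both centered at a point $x_0(t)$. Then $|\varpi'|\le2b_0\varpi$. Apply Lemma \ref{flux} with $b_0<b_1$ and $\mathcal B=(x_*-L_0,\infty)$. The integrals of $e$, $|q|$ and $J^2$ are bounded uniformly in time. For small $\delta$, we therefore get
\[
\int\varpi q\le v(t)\int\varpi e+Ce^{-2b_0(x_*-x_0)},
\]
where $v=s'$ for $|t|\ge T_1$, and $v$ is a large constant for $|t|<T_1$.

Fix $t_0$, and let $\dot x_0=v$ with $x_0(t_0)=x_*(t_0)-L$. For $t\ge t_0$ we have $x_*-x_0\ge L+(s-s')(t-t_0)-C$. Since $U$ is conservative,
\[
\frac d{dt}\int\psi e=\int\varpi(ve-q)\ge-Ce^{-2b_0(x_*-x_0)} .
\]
By hypothesis, $\int\psi e\to0$ as $t\to+\infty$. Integration over $(t_0,\infty)$ proves \eqref{left}. In particular,
\begin{equation}\label{leftw}
\int\big(e^{-b(x-x_*)}+e^{-2b(x-x_*)}\big)e\,dx\le C .
\end{equation}

\emph{Step 2: The left-moving component.} Let $R_j=R_{c_j}(x-c_jt-a_j)$, with potentials $\phi_j$, and let $W=U-R_1-R_2$. Then
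\begin{equation}\label{B}
\partial_tB[W]-\sigma(\px)\px B[W]=-\px g,\qquad g=\cN(U)-\cN(R_1)-\cN(R_2).
\end{equation}
We claim that
\begin{equation}\label{g}
\|e^{-bx}g\|_{L^1}\le\begin{cases}Ce^{-bst},&t\ge0,\\ Ce^{(\lambda-bc_1)t},&t\le0.\end{cases}
\end{equation}
The first bound follows from \eqref{N} and \eqref{leftw}.

For the second, let $\mathbf W=(W,\varphi,\varphi_x)$, where $\varphi=\phi-\phi_1-\phi_2$. By \eqref{rate} and \eqref{leftw},
\[
\|\mathbf W\|_{L^2}\le Ce^{\lambda t},\qquad\|e^{-b(x-c_1t)}\mathbf W\|_{L^2}\le C .
\]
The operator $(1-\px^2)^{-1}$ in \eqref{N} is bounded on the weighted $L^1$ space. Apart from this operator, the terms of $g$ are bounded by
\[
C\big(|R_1||R_2|+(|R_1|+|R_2|)|\mathbf W|+|\mathbf W|^2\big).
\]
Each of these has integral $O(e^{\lambda t})$ against $e^{-b(x-c_1t)}$. For the last one, we use the Cauchy-Schwarz inequality and the two bounds on $\mathbf W$. This proves \eqref{g}.

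Let $\mathcal X=H^{-2}_{-b}$. On the line $\operatorname{Re}\kappa=b$ we have
\[
\operatorname{Im}(\kappa^2\sigma(\kappa)^2)=(K+|1-\kappa^2|^{-2})\operatorname{Im}\kappa^2 .
\]
So $\kappa\sigma(\kappa)$ is never imaginary there, and its real part is positive. Consequently $e^{-\tau\sigma(\px)\px}$ is a contraction on $\mathcal X$ for $\tau\ge0$. By \eqref{leftw}, $B[W]\to0$ in $\mathcal X$ as $t\to+\infty$. We solve \eqref{B} backwards from $t=+\infty$. Using $L^1\subset H^{-1}$, \eqref{g} and $\lambda<bc_1$, we obtain
\begin{equation}\label{Bbound}
\|B[W](t)\|_{\mathcal X}\le Ce^{(\lambda-bc_1)t}\qquad(t\le0).
\end{equation}

\emph{Step 3: The limit $t\to-\infty$.} Pass to the frame of the faster wave, and let $\widehat W=e^{-\lambda t}W(t,\cdot+c_1t)$. By \eqref{rate} and \eqref{Bbound}, $\widehat W$ is bounded in $L^2$ and $B[\widehat W]$ is bounded in $\mathcal X$ for $t\le0$. Moreover,
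\[
\partial_t\widehat W+(\lambda-\cL)\widehat W=-\px\big(0,\ D\cN(R)e^{-\lambda t}R_2+e^{-\lambda t}\tilde g\big),
\]
where $\tilde g=\cN(U)-\cN(R)-D\cN(R)(R_2+W)-\cN(R_2)$.

Fix $\kappa\in(\gamma_2,\min(1,2\gamma_2))$. By Taylor's formula and \eqref{green}, the $L^1$ norm of $\tilde g$ on a bounded interval is at most
\[
C\int e^{-\kappa|x|}(|R_2|^2+|W|^2)\,dx=o(e^{\lambda t}).
\]
Also, $e^{-\lambda t}R_2\to\alpha E_\nu$ pointwise, with $\nu=\gamma_2$ and $\alpha>0$, and this family is dominated by $Ce^{\nu x}$.

Let $y$ be a weak $L^2$ limit of $T^{-1}\int_{-2T}^{-T}\widehat W\,dt$ as $T\to\infty$. Then $(\lambda-\cL)(y+\alpha E_\nu)=0$, so $y=\alpha(y_\nu-E_\nu)$. On the other hand, $B[y]\in L^2\cap\mathcal X$. Hence the left side of \eqref{laplace} extends analytically to $0<\operatorname{Re}\kappa<b$. Since $\mu<b$, there is no pole at $\mu$, and $\fa(\nu)=0$.
\end{proof}

\section{Nonvanishing of the emission coefficient}\label{secnon}

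\subsection{A weak wave overtaken by a wave of any amplitude}

\begin{proposition}\label{zero}
The function $\fa$ extends analytically to $\nu=0$. Its value there is given by \eqref{a0}, and it is positive.
\end{proposition}

\begin{proof}
For small $\nu>0$, the function $y_\nu-E_\nu$ lies in $L^2_\beta$ by \eqref{asym}. It is obtained by applying the resolvent to a function which is analytic in $\nu$ near $0$. Also, $\lambda$ is a local coordinate at $\nu=0$. Hence, in $e^{\beta|x|}L^2$,
\[
y_\nu=\lambda^{-2}y_{-2}+\lambda^{-1}y_{-1}+y_0+O(\lambda).
\]
Here $y_{-1}\in\operatorname{Ran}\cP$, $y_0-(1,\V)\in L^2_\beta$, $y_{-2}=\cL y_{-1}$ and $y_{-1}=\cL y_0$.

Since $\lambda Z(y_\nu)=Z(\cL y_\nu)=0$, the functional $Z$ vanishes on each coefficient. As $Q'\ne0$, the function $y_{-1}$ is a multiple of $\px R$, and $y_{-2}=0$. By \eqref{symm}, $y_0-Y_s-\V Y_g$ lies in $L^2_\beta$ and is annihilated by $\cL^2$. Together with \eqref{Z}, this gives
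\begin{gather*}
y_0=Y_s+\V Y_g+\tau\partial_cR+\mathrm{const}\cdot\px R,\qquad y_{-1}=-(\V+\tau)\px R,\\
\tau=-\frac{(c+\V)M-Q/2}{Q'} .
\end{gather*}

We have $D\cN(R)\px R=\px\cN(R)$ and $\mu/\lambda\to(c+\V)^{-1}$. So $\fa$ has no pole at $0$, and
\[
\fa(0)=\int D\cN(R)y_0\,dx-(\V+\tau)(c-\V)M .
\]
The function $Y_g$ contributes $2cM$ to the integral, by \eqref{N}. The function $\partial_cR$ contributes $\mathcal M'=cQ'+Q/2$. For $Y_s$, we integrate the second component of the identity $(D\cF(R)-c)Y_s=(-c,\V^2)$ and obtain $\mathcal M/2$. Therefore
\[
\begin{split}
\fa(0)&=\tfrac12(c+\V)^2M+\tau\big(cQ'+Q/2-(c-\V)M\big)\\
&=\frac{cQ-\mathcal M}2+\frac{(cM-Q/2)^2-\V^2M^2}{Q'} .
\end{split}
\]
By Lemma \ref{MQS}, this equals \eqref{a0} and is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $\fa$ is analytic on $[0,\gamma)$ and not identically zero. So $\Sigma(c_1)$ has no accumulation point in $[\V,c_1)$. Statement (2) is Proposition \ref{criterion}.

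A solution as in (1) would have the same total energy at $t=-\infty$ and at $t=+\infty$. It would thus be conservative. It would also tend to zero in the region $x<st$ as $t\to+\infty$, for $s_*<s<c_2$. This contradicts (2).
\end{proof}

\subsection{The KdV scaling: proof of Theorem \ref{small}}
Consider a sequence of pairs $(c_1,c_2)$ such that
\[
\ve=c_1-\V\to0,\qquad k=\nu/\gamma\to k_0\in(0,1),\qquad\fa(\nu)=0 .
\]
Since $(c_2-\V)/\ve\to k_0^2$, it suffices to prove that $k_0^2=2/3$. Note that $\lambda$ and $\mu$ are of order $\ve^{3/2}$.

\emph{Step 1: The mass coordinate.} From now on, $\rho$ and $\phi$ belong to the faster wave, and primes denote derivatives with respect to $z=\int_0^x\rho$. Set
\[
\rho_e=e^\phi,\quad\theta=1-\frac1\rho,\quad\theta_e=1-\frac1{\rho_e},\quad a=c^2-K\rho^2,\quad a_e=\rho\rho_e .
\]
Let $y$ solve $(\lambda-\cL)y=0$, with potential perturbation $\varphi$. Define
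\[
N=\frac{cy_1-y_2}\lambda,\qquad\xi=\frac N\rho,\qquad\xi_e=\frac{N+\varphi_x}{\rho_e}.
\]
Then $N_x=y_1$ and $(N+\varphi_x)_x=\rho_e\varphi$. Using \eqref{profile}, the linearized momentum equation becomes $\lambda^2\xi-2c\lambda\xi'+(a\xi'-a_e\xi_e')'=0$. The Poisson equation becomes $(a_e\xi_e')'=\rho_e(\xi_e-\xi)$. We write these equations as
\begin{equation}\label{lag}
\left\{\begin{aligned}
&\lambda^2\xi-2c\lambda\xi'+(a\xi')'+\rho_e(\xi-\xi_e)=0,\\
&-(a_e\xi_e')'-\rho_e(\xi-\xi_e)=0 .
\end{aligned}\right.
\end{equation}

Let $X=\gamma z/2$ and $\Psi=\operatorname{sech}^2X$. By \cite[Theorem 2.1]{BK2}, $\theta/\ve\to3\Psi/\V$ together with all $X$-derivatives, and $\theta/\ve$ has a uniform exponential bound in $X$. By \eqref{profile}, $(\theta')^2=\gamma^2\theta^2(1+O(\theta/\ve))$. Integration of this identity improves the bound to $\theta\le C\ve e^{-2|X|}$. By the ODE, the same bound holds for the $X$-derivatives.

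Fix $k_1\in(k_0,1)$. We write $\cO(\ve^p)$ for functions whose $X$-derivatives of each order are bounded by $C\ve^pe^{-2k_1|X|}$. By \eqref{profile}, $\rho_e-1$, $\theta_e$ and $\phi$ are all equal to $\theta+\cO(\ve^2)$.

\emph{Step 2: The limit of the scattering solution.} Let $(\xi,\xi_e)$ correspond to $y_\nu$, normalized by $\xi\sim e^{\nu z}$ as $z\to+\infty$. With $d=\gamma/2$ and $\Lambda=\lambda/d^3$, put
\[
\mathbf w=\Big(\xi,\ \frac{a_e\xi_e'}d,\ \frac{\xi_e-\xi}{d^2},\ \frac{a_e\xi_e'-a\xi'+2c\lambda\xi}{\lambda d^2}\Big).
\]
Then \eqref{lag} takes the form $\partial_X\mathbf w=\mathbb A\mathbf w$, namely
\begin{align*}
\partial_Xw_1&=\frac{w_2+2c\Lambda d^2w_1-\Lambda d^4w_4}a,&\partial_Xw_2&=\rho_ew_3,\\
\partial_Xw_3&=\frac{a-a_e}{aa_ed^2}w_2-\frac{2c\Lambda w_1-\Lambda d^2w_4}a,&\partial_Xw_4&=\Lambda w_1 .
\end{align*}
The matrix $\mathbb A$ converges uniformly to a limit $\mathbb A_0$, and it differs from its value at infinity by $\cO(1)$. We have $(a-a_e)/d^2\to4-12\Psi$ and $2c\Lambda\to\Lambda_0:=8k_0(1-k_0^2)$. In the limit system, the first component therefore solves the linearized KdV equation
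\begin{equation}\label{kdv}
L_0\partial_X\eta=\Lambda_0\eta,\qquad L_0=-\partial_X^2+4-12\Psi .
\end{equation}
Its classical explicit solutions are
\[
\eta_\kappa=e^{2\kappa X}(\kappa-\tanh X)^2,\qquad8\kappa(1-\kappa^2)=\Lambda_0 ,
\]
as one checks by substitution. Two of the roots $\kappa$ are positive, and the third satisfies $\kappa_-<-1$.

Let $\delta=k_1-k_0$, and use the weight $e^{\delta X}$. The exponents of $\mathbb A_0$ at infinity are $0$ and the three numbers $2\kappa$. So $\partial_X-\mathbb A_0:H^1_\delta\to L^2_\delta$ is Fredholm of index zero. The first component of an element of its kernel is a multiple of $\eta_{\kappa_-}$. This function grows like $e^{2\kappa_-X}$ as $X\to-\infty$, so the multiple is zero. The element is then constant, and hence zero. Thus the operator is invertible, and $(\partial_X-\mathbb A)^{-1}$ converges to its inverse in norm.

Subtract from $\mathbf w$ the exponential solution $e^{2kX}\mathbf v$ of the system at infinity, where $v_1=1$. By \eqref{asym}, the difference lies in $H^1_\delta$. It solves an inhomogeneous system whose right side converges in $L^2_\delta$. We conclude that
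\begin{equation}\label{limit}
\xi,\ \xi_e\to\frac{\eta_{k_0}}{(1-k_0)^2}\quad\text{pointwise in }X,\qquad|\xi|+|\xi_e|\le C(e^{2kX}+e^{-\delta X}).
\end{equation}

\emph{Step 3: An approximate left-moving solution.} By \eqref{symm}, the function $Y_s-\V(Y_g-t\px R)$ solves $\partial_ty=\cL y$. For this solution we have $N=\frac12(x\rho+z)+(c+\V\rho)t$. Hence \eqref{lag}, with $\lambda$ replaced by $\partial_t$, has the exact solution
\[
\xi=f\big((c+\V)t+G\big),\qquad\xi_e=f_e\big((c+\V)t+G+h\big),
\]
where
\begin{gather*}
f=1-\frac{c\,\theta}{c+\V},\qquad f_e=1-\frac{c\,\theta_e}{c+\V},\\
G=\frac{x+z/\rho}{2f},\qquad G+h=\frac{x+(z+\phi_x)/\rho_e}{2f_e}.
\end{gather*}
Since $x=z-\int_0^z\theta$, these formulas give
\begin{equation}\label{expand}
\begin{gathered}
f=1-\frac\theta2-\frac{\ve\theta}{4\V}+\cO(\ve^3),\qquad h=\frac{\theta'}2+\cO(\ve^{5/2}),\\
g:=G'=1-\frac\theta2+g_2+\cO(\ve^3),\qquad g_2=\frac\ve{4\V}(z\theta)'-\frac14\Big(\theta\int_0^z\theta\Big)' .
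\end{gathered}
\end{equation}

Let $\mathsf a=af^2$, $\mathsf e=a_ef_e^2$ and $\mathsf k=\rho_eff_e$. The pair $(f,f_e)$ solves \eqref{lag} with $\lambda=0$. So, for $(\xi,\xi_e)=(fp,f_ep_e)$, the left sides of \eqref{lag} multiplied by $f$ and $f_e$ are
\begin{equation}\label{gauge}
\begin{gathered}
\lambda^2f^2p-c\lambda\big(2f^2p'+(f^2)'p\big)+(\mathsf ap')'+\mathsf k(p-p_e),\\
-(\mathsf ep_e')'-\mathsf k(p-p_e).
\end{gathered}
\end{equation}
Inserting the exact solution, and integrating the sum of the two equations from infinity, we obtain
\begin{equation}\label{first}
\big(\mathsf e(g+h')\big)'=\mathsf kh,\qquad\mathsf ag-\mathsf e(g+h')=(c+\V)(cf^2-\V).
\end{equation}

Now take
\[
p=e^{\mu G},\qquad p_e=p\,\frac{1+\mu h}{1-\mu^2},\qquad\lambda=\mu(c+\sigma(\mu)),
\]
and denote the two expressions in \eqref{gauge} by $p\mathcal R$ and $p\mathcal R_e$. On the rest state this choice is an exact solution, so $\mathcal R$ and $\mathcal R_e$ vanish at infinity. We expand them in powers of $\mu$.

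The terms of order $0$ vanish, and those of order $1$ vanish by \eqref{first}. Each term of order $3$ contains $h$ or a derivative, so it is $\mu^3\cO(\ve^{3/2})$. The higher terms are $\mu^4\cO(\ve)$. Therefore
\begin{align*}
\mu^{-2}\mathcal R&=(c+\V)^2f^2-2c(c+\V)f^2g+\mathsf ag^2-\mathsf k+\cO(\ve^3),\\
\mu^{-2}\mathcal R_e&=\mathsf k-\mathsf eg^2-\mathsf egh'-(\mathsf egh)'+\cO(\ve^3).
\end{align*}
Since $\mathsf k=1+\cO(\ve^2)$ and $\mathsf e=1+\theta+\cO(\ve^2)$, we have $\mu^{-2}\mathcal R_e=\cO(\ve^2)$. By \eqref{first} and \eqref{expand},
\[
\begin{split}
\mu^{-2}(\mathcal R+\mathcal R_e)&=(c+\V)\big[\V(f^2-1)-(g-1)(cf^2+\V)\big]-(\mathsf egh)'+\cO(\ve^3)\\
&=-\tfrac12\V^2\theta^2-4\V^2g_2-\tfrac12\theta''+\cO(\ve^3).
\end{split}
\]
The terms of order $\ve$ have cancelled. Using $\theta/\ve\to3\Psi/\V$, $\gamma^2/\ve\to2\V$ and $\Psi_{XX}=4\Psi-6\Psi^2$, we get
\begin{equation}\label{r0}
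\frac{\mathcal R+\mathcal R_e}{\mu^2\ve^2}\to r_0:=9(3\Psi^2-2\Psi)-3(2\Psi+X\Psi_X).
\end{equation}

\emph{Step 4: Green's identity.} The reflected pair $(\check\xi,\check\xi_e)(z)=(\xi,\xi_e)(-z)$ solves \eqref{lag} with $-\lambda$ in place of $\lambda$, which is the transposed system. With $(\tilde\xi,\tilde\xi_e)=(fp,f_ep_e)$, we therefore have
\begin{gather*}
p\Big(\frac{\check\xi\,\mathcal R}f+\frac{\check\xi_e\mathcal R_e}{f_e}\Big)=\Omega',\\
\Omega=a(\check\xi\tilde\xi'-\check\xi'\tilde\xi)-2c\lambda\check\xi\tilde\xi-a_e(\check\xi_e\tilde\xi_e'-\check\xi_e'\tilde\xi_e).
\end{gather*}
Since $\fa(\nu)=0$, we have $A_\nu=0$ in \eqref{asym}. So $\Omega=O(e^{(\mu-\mu')z})\to0$ as $z\to+\infty$.

As $z\to-\infty$, the leading term of $\Omega$ is the same bilinear form, evaluated on two exact exponential solutions for the rest state. This term is independent of $z$ and proportional to $e^{(\mu-\nu)z}$, so it is zero. The other terms tend to zero, because $\nu<k_1\gamma$. Hence the integral of $\Omega'$ vanishes.

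We divide by $\mu^2\ve^2$ and integrate in $X$. We have $p\to1$ pointwise and $p\le Ce^{o(1)|X|}$. By \eqref{limit}, \eqref{r0}, dominated convergence and the evenness of $r_0$,
\begin{equation}\label{orth}
\int\eta\,r_0\,dX=0,\qquad\eta=\eta_{k_0}.
\end{equation}

It remains to evaluate this integral. By \eqref{kdv}, $\int\eta\big((L_0w)_X+\Lambda_0w\big)=0$ for smooth $w$ decaying like $|X|e^{-2|X|}$. Take first $w=\Psi_X$, for which $L_0w=0$. Then take $w=2\Psi+X\Psi_X$, for which $L_0w=-8\Psi$. This gives
\[
\int\eta\,(2\Psi+X\Psi_X)\,dX=0 .
\]
Next, let $I_j=\int e^{2k_0X}\Psi^j\,dX>0$. Integration by parts yields
\[
\int e^{2k_0X}\Psi^j\tanh X\,dX=\frac{k_0}jI_j,\qquad I_{j+1}=\frac{2(j^2-k_0^2)}{j(2j+1)}I_j .
\]
Hence $\int\eta\Psi=I_2/2$ and $\int\eta\Psi^2=(1+k_0^2)I_2/5$. Consequently
\[
\int\eta\,r_0\,dX=\frac95\,(3k_0^2-2)\,I_2 .
\]
By \eqref{orth}, $k_0^2=2/3$. This proves Theorem \ref{small}. \qed

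\section{Some remarks and open questions}\label{remarks}

\subsection{The exceptional speeds}
The zero of $\fa$ found above means only that one obstruction disappears. The slower wave also scatters the tail of the faster one, at the rate $\gamma_1(c_1-c_2)$. We expect this second front to exclude elastic collisions at the ratio $2/3$ as well, but we have not proved it. We also do not claim that $\ve_0$ in Theorem \ref{small} is uniform as the ratio approaches $0$ or $1$.

\subsection{Large amplitudes}
Theorem \ref{main} holds up to the speed $c_*$, and its proof does not use smallness. However, the only information on $c_*$ that we use is the inequality $c_*>\V$ from \cite{BK2}. Any enlargement of the known range of linear stability extends the theorem to that range.

\subsection{The size of the defect and other collisions}
Our argument gives no lower bound for the energy of the wake. The cancellation in \eqref{r0} indicates that it is very small in the KdV regime, in line with the computations in \cite{LS}. Head-on collisions are not covered. Neither is the cold ion case $K=0$, in which the energy does not control the density in $L^2$.

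\end{document}
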